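# Lacunary spherical maximal operators: failure of weak type (1,1) and the exact $L^p$ range on hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Zhang proved that the lacunary spherical maximal operator on $\mathbb H^n$ is bounded on $L^p$ for $1<p\le\infty$. We settle the endpoint: for every $n\ge2$ it is not of weak type $(1,1)$, and both its local and its global part fail. The proof also applies to $\mathbb R^n$, where it answers the weak type $(1,1)$ problem for the classical lacunary spherical maximal function in the negative. In both spaces, lacunary spherical means of an integrable function can diverge almost everywhere. We also extend the Wang–Zhang theorem to arbitrary sets of radii in $\mathbb H^n$, with the exact critical exponent.

## 1. Introduction

Let $X$ be $\mathbb H^n$ or $\mathbb R^n$, with $n\ge2$. Let $a(r)$ be the area of a geodesic sphere of radius $r$, and let $A_rf(x)$ be the mean of $f$ over the sphere of radius $r$ about $x$. For $E\subset(0,\infty)$ put
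$$\mathcal M_Ef=\sup_{r\in E}|A_rf|.$$
For uncountable $E$, bounds are understood a priori, for $f\in C_c(X)$.

### Known results

On $\mathbb H^n$, the full maximal operator is bounded for $p>n/(n-1)$, by El Kohen [9] and Ionescu [11]. Wang and Zhang [20] proved that $\mathcal M_\Lambda$ is bounded for $1<p\le\infty$, where
$$\Lambda=\{2^{-j}:j\ge1\}\cup\{1,2,3,\dots\}.$$
Dakshi and Pusti [7] extended this to rank one symmetric spaces, with the same radii and the same range of $p$.

On $\mathbb R^n$, the operator with radii $2^k$ is bounded for $p>1$, by Calderón [1] and Coifman–Weiss [6]. Seeger, Wainger and Wright [17] found the critical exponent for arbitrary sets of radii.

Near $L^1$, Christ [3] proved that the Euclidean lacunary operator maps $H^1$ to $L^{1,\infty}$. Seeger, Tao and Wright [16] proved a weak $L\log\log L$ estimate. Cladek and Krause [4] improved this to $L\log\log\log L\,(\log\log\log\log L)^{1+\epsilon}$. Weak type $(1,1)$ has remained open; see [13] for a statement from October 2026. The recent counterexamples of Zhou [21] and Cen–Hong–Wu [2] concern specially constructed measures with Fourier decay, not the sphere.

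### New results

**Theorem A.** *Let $X=\mathbb H^n$ or $\mathbb R^n$, $n\ge2$. Let $E$ be either*

1. *a sequence $r_k\uparrow\infty$ with $\sup_k a(r_{k+1})/a(r_k)<\infty$, such as $r_k=k$ in $\mathbb H^n$ or $r_k=2^k$ in $\mathbb R^n$; or*
2. *the set $\{2^{-j}:j\ge1\}$.*

*Then $\mathcal M_E$ is not of weak type $(1,1)$, nor of restricted weak type $(1,1)$. Moreover, there is $0\le f\in L^1(X)$ with*
$$\limsup_{j\to\infty}A_{2^{-j}}f(x)=\infty\qquad\text{for almost every }x\in X.$$

The failure for integer radii in $\mathbb H^n$ contrasts with the weak type $(1,1)$ bounds for balls in $\mathbb H^n$ [19] and for spheres in homogeneous trees [15].

For the second result, put $I_k=[2^{k-1},2^k]$ for integers $k\le0$ and $I_k=[k,k+1]$ for $k\ge1$. Write $k_\pm=\max(\pm k,0)$. For $j\ge0$, let $N_{k,j}$ be the least number of intervals of length $2^{-j-k_-}$ that cover $E\cap I_k$. Define
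$$\beta(E)=\inf\Big\{\beta\ge0:\ \sup_{k\in\mathbb Z,\,j\ge0}\frac{N_{k,j}}{(2^je^{k_+})^{\beta}}<\infty\Big\}\in[0,1],\qquad p_E=1+\frac{\beta(E)}{n-1}.$$

**Theorem B.** *For every nonempty $E\subset(0,\infty)$, the operator $\mathcal M_E$ is bounded on $L^p(\mathbb H^n)$ if $p_E<p\le\infty$. It is not of weak type $(p,p)$ if $1\le p<p_E$.*

Thus the conclusion of the Wang–Zhang theorem holds exactly when $\beta(E)=0$. This includes $\Lambda$, and also $\Lambda\cup\{m^\epsilon:m\ge1\}$ for every $\epsilon>0$. By contrast, $E=\{\log m:m\ge2\}$ has $N_{k,j}\approx\min(2^j,e^k)$ for $k\ge1$, so $p_E=(2n-1)/(2n-2)$.

### Method

To prove Theorem A, we regard a function $f$ as a mass distribution on the unit tangent bundle and alternate two operations.

- *Thinning* (Section 5) selects a small, fixed amount of this mass that produces level sets for $M$ different radii at once. It uses the fact that spheres of different radii that are tangent at one point are tangent nowhere else.
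- *Regeneration* (Section 4) changes $f$ at a very fine scale. It preserves the averages already produced, and concentrates $f$ in the unused directions so that these become useful for larger radii.

Since $M$ is arbitrary, iteration contradicts weak type $(1,1)$.

Regeneration rests on a version for measures of the Venetian blind constructions of Davies [8] and Falconer [10]. We write it with binary digits, in the spirit of Keich [12]. The use of blinds to distinguish curved from straight projections goes back to Mattila [14]. The proof of Theorem B adapts the scheme of [17].

## 2. Averages on the unit tangent bundle

Identify $X$ with a Lie group acting simply transitively on $X$ by isometries. For $\mathbb R^n$ use translations. For the upper half-space use horizontal translations and dilations. Let $o$ be the identity, and let $\operatorname{Exp}:\mathbb R^n=T_oX\to X$ be the Riemannian exponential map. It is a diffeomorphism and does not decrease distances.

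Left translation identifies the unit tangent bundle with $X\times S$, where $S=S^{n-1}$. Let $\sigma$ be the normalized measure on $S$. The geodesic flow $\Phi_r$ preserves $dy\,d\sigma(\theta)$, and the base point of $\Phi_r(y,\theta)$ is
$$\pi_r(y,\theta)=y\operatorname{Exp}(r\theta).$$
For a bounded Borel function $F$ on $X\times S$, define
$$T_rF(x)=\int_SF(\Phi_{-r}(x,\omega))\,d\sigma(\omega).$$
The operator $T_r$ is positive, preserves integrals, and commutes with left translations. For functions $f,h$ on $X$,
$$T_r(f\otimes1)=A_rf,\qquad T_r\big(F\cdot(h\circ\pi_r)\big)=h\,T_rF. \tag{1}$$

Until the end of Section 5, fix a sequence as in Theorem A(1). Write $a_k,A_k,T_k,\pi_k$ for the objects with radius $r_k$. Passing to a subsequence, we may assume that
$$2\le a_{k+1}/a_k\le Q\qquad(k\ge1) \tag{2}$$
for some constant $Q$.

Since $a'/a$ is bounded on $[r_1,\infty)$, there is $r_*>0$ with $2r_*<r_1$ and $2r_*<r_{k+1}-r_k$ for all $k$. Let $B$ be the open ball $B(o,r_*)$. If $F$ vanishes outside $B\times S$, then $T_kF$ vanishes outside
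$$\Omega_k=\{x:|d(o,x)-r_k|<r_*\}.$$
These annuli are pairwise disjoint.

Seen from distance $R>r_*$, the ball $B$ has angular radius $\arcsin(r_*/R)$ in $\mathbb R^n$ and $\arcsin(\sinh r_*/\sinh R)$ in $\mathbb H^n$. Hence $\|A_k1_B\|_\infty\lesssim1/a_k$, and
$$\sum_k\|A_k1_B\|_\infty<\infty. \tag{3}$$

We will also use that $u\mapsto|\{u>\lambda\}|$ is lower semicontinuous on $L^1$ for $\lambda>0$.

## 3. Three geometric lemmas

Identify the hemisphere $S_+=\{\theta\in S:\theta_n>0\}$ with $\mathbb R^{n-1}$ by $(\theta',\theta_n)\mapsto\theta'/\theta_n$. A *slab* is a set $\{x\in\mathbb R^{n-1}:s_0\le w\cdot x\le s_1\}$ with $|w|=1$ and $s_0<s_1$. As a subset of $S_+$, it consists of the directions orthogonal to some point of the segment $\{(w,-s):s_0\le s\le s_1\}\subset\mathbb R^n$.

**Lemma 1.** *Every measurable subset of $S_+$ can be approximated in $\sigma$-measure by finite unions of slabs.*

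*Proof.* Let $\mathcal C_d$ be the class of subsets of $\mathbb R^d$ whose indicators are $L^1_{\rm loc}$ limits of indicators of finite unions of slabs. It is closed under finite unions, $L^1_{\rm loc}$ limits and invertible affine maps. Since $\sigma$ is finite and absolutely continuous in our coordinates, it suffices to show that $[0,1]^d\in\mathcal C_d$. This is trivial for $d=1$.

For $d=2$ we use Davies' theorem [8]: a measurable planar set $P$ of finite measure is contained in a union $P^*$ of full lines with $|P^*\setminus P|=0$. Take $P=[0,1]^2$ and an open set $O\supset P^*$ with $|O\setminus P|<\epsilon$. Fix a large closed disc. Each of the lines is the axis of a strip whose intersection with the disc lies in $O$. By compactness, finitely many of these strips cover $P$. Hence $P\in\mathcal C_2$.

For $d\ge3$ put $P_j=[0,1]^j\times\mathbb R^{d-j}$. The set $P_1$ is a slab. Suppose that $P_j\in\mathcal C_d$ and $j<d$. For every planar strip $W$, the set $[0,1]^{j-1}\times W\times\mathbb R^{d-j-1}$ is an affine image of $P_j$, so it lies in $\mathcal C_d$. The planar case now gives $P_{j+1}\in\mathcal C_d$. ∎

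For a probability density $g\in C_c^\infty(\mathbb R^n)$, its *marginals* are the probability densities
$$p_\theta(t)=\int_{\{z:\,\theta\cdot z=t\}}g,\qquad\theta\in S.$$

**Lemma 2.** *Let $\Theta\subset S_+$ be a finite union of slabs, and let $K\subset S_+\setminus\Theta$ be compact. There is a constant $C(K,\Theta)$ such that, for every $\tau>0$, some probability density $g\in C_c^\infty(\mathbb R^n)$ satisfies*
$$\|p_\theta\|_\infty\le C(K,\Theta)\quad(\theta\in K),\qquad|\operatorname{supp}p_\theta|\le\tau\quad(\theta\in\Theta).$$

It is essential that the constant does not depend on $\tau$.

*Proof.* We may assume $\Theta\neq\emptyset$. Let $L_1,\dots,L_m$ be the segments associated with the slabs. By compactness there is $c>0$ with $|\theta\cdot e|\ge c$ for all $\theta\in K$ and $e\in\bigcup_iL_i$.

Given an integer $J\ge1$, define points $e_1,e_2,\dots$ as follows. Traverse $L_1$ in $J$ equal steps, and stay at its endpoint for $J$ more steps. Then jump to the start of $L_2$ and repeat. After traversing $L_m$, stay constant. The total variation $\ell=\sum_j|e_{j+1}-e_j|$ does not depend on $J$. Put
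$$\mu_j=\exp\Big(-c^{-1}\sum_{i<j}|e_{i+1}-e_i|\Big),\qquad Z=\sum_{j\ge1}\varepsilon_j2^{-j}\mu_je_j,$$
where the $\varepsilon_j$ are independent uniform signs.

*Directions in $K$.* Let $\theta\in K$ and $b_j=\mu_j|\theta\cdot e_j|$. Since
$$|\theta\cdot e_{j+1}|\le|\theta\cdot e_j|\,\big(1+c^{-1}|e_{j+1}-e_j|\big),$$
the sequence $b_j$ is nonincreasing. Also $b_j\ge b_*:=ce^{-\ell/c}$.

The variable $\theta\cdot Z$ has the law of $Y(\varepsilon)=\sum_j\varepsilon_j2^{-j}b_j$. The variable $U(\varepsilon)=\sum_j\varepsilon_j2^{-j}$ is uniform on $[-1,1]$. Suppose that $\varepsilon,\varepsilon'$ first differ at an index $i$, with $\varepsilon_i=1$. Since $b_j-b_*$ is nonnegative and nonincreasing,
$$\sum_j(\varepsilon_j-\varepsilon'_j)2^{-j}(b_j-b_*)\ge2(b_i-b_*)\Big(2^{-i}-\sum_{j>i}2^{-j}\Big)=0.$$
Thus $Y(\varepsilon)-Y(\varepsilon')\ge b_*(U(\varepsilon)-U(\varepsilon'))\ge0$. So for an interval $I$, the event $Y\in I$ confines $U$ to an interval of length $|I|/b_*$. Therefore $\theta\cdot Z$ has density at most $1/(2b_*)$.

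*Directions in $\Theta$.* Let $\theta$ be orthogonal to $e\in L_i$. Choose an index $j_0\le m(2J+1)$ in the traversal of $L_i$ for which $e_{j_0}$ is nearest to $e$. Then
$$|\theta\cdot e_{j_0+l}|\le C(l+1)/J\qquad(l\ge0),$$
with $C$ depending only on the segments. For $l\le J$ this holds by construction, and for $l>J$ because the $e_j$ are bounded. The terms with $j>j_0$ therefore contribute $O(2^{-j_0}/J)$ to $\theta\cdot Z$. So $\theta\cdot Z$ lies in a union of $2^{j_0}$ intervals of length $O(2^{-j_0}/J)$.

Let $g$ be the convolution of the law of $Z$ with a smooth probability density supported in the ball of radius $2^{-m(2J+1)}/J$ about $0$. The bound for $\theta\in K$ persists, and $|\operatorname{supp}p_\theta|=O(1/J)$ uniformly on $\Theta$. Take $J$ large. ∎

If $z$ has density $g$, let $g^\delta$ be the density on $X$ of $\operatorname{Exp}(\delta z)$.

**Lemma 3.** *Fix $k$ and a probability density $g\in C_c^\infty(\mathbb R^n)$. As $\delta\to0$,*
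$$\delta a_k\,(A_kg^\delta)\big(\pi_k(\operatorname{Exp}(\delta z),\theta)\big)\longrightarrow p_\theta(\theta\cdot z), \tag{4}$$
*uniformly for $z\in\operatorname{supp}g$ and $\theta\in S$. If $\|p_\theta\|_\infty\le C_1$ for all $\theta$ in a compact set $K$, then for small $\delta$,*
$$\|T_k(g^\delta\otimes1_K)\|_\infty\le\frac{2C_1}{\delta a_k}. \tag{5}$$

*Proof.* Let $x=\pi_k(\operatorname{Exp}(\delta z),\theta)$, and use the coordinates $w\mapsto\operatorname{Exp}(\delta w)$. The sphere of radius $r_k$ about $x$ is the zero set of
$$\psi(w)=\delta^{-1}\big(r_k-d(x,\operatorname{Exp}(\delta w))\big).$$
We have $\psi(z)=0$ and $\nabla\psi(z)=\theta+O(\delta)$, and $\nabla^2\psi=O(\delta)$ on bounded sets. So $\psi(w)=\theta\cdot(w-z)+O(\delta)$ in $C^1$ on bounded sets, uniformly in $z$ and $\theta$.

In these coordinates, the metric is $\delta^2(1+O(\delta))$ times the Euclidean one, and $g^\delta=\delta^{-n}(1+O(\delta))g$. Hence the integral of $g^\delta$ over the sphere is $\delta^{-1}(p_\theta(\theta\cdot z)+o(1))$. This proves (4).

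If $T_k(g^\delta\otimes1_K)(x)\ne0$, then $x$ has the above form with $\theta\in K$ and $z\in\operatorname{supp}g$. Since $T_k(g^\delta\otimes1_K)\le A_kg^\delta$, (5) follows. ∎

## 4. Regeneration

Call a pair $(f,F)$ of bounded Borel functions *admissible* if $f$ is a probability density with compact support in $B$, and
$$0\le F(y,\theta)\le f(y)1_{S_+}(\theta).$$
The function $F$ records the mass that has already been used. In the next proposition, $V$ is the mass made available for the next step.

**Proposition 4.** *Let $(f,F)$ be admissible with $\|F\|_1\le1/8$. Let $k_0\ge1$, $0<\epsilon<1$ and $H\ge1$. Then there are integers $k_2>k_1>k_0$ and nonnegative Borel functions $f',F',V$ such that $(f',F'+V)$ is admissible and the following hold.*

**(a)** *$\|T_kF'-T_kF\|_1\le\epsilon$ for $1\le k\le k_0$.*

**(b)** *$\|V\|_1\ge1/4$.*

**(c)** *Whenever $V(v)>0$, there is $\rho\in[Ha_{k_1},a_{k_2}]$ with*
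$$|A_kf'(\pi_kv)-\rho/a_k|\le1\qquad(k_1\le k\le k_2).$$

*Proof.* Put $\kappa=\epsilon/(100k_0)$.

**Step 1: finitely many sets of directions.** We find finitely many bounded functions $f_\alpha\ge0$ with $\sum_\alpha f_\alpha=f$, finite unions of slabs $\Theta_\alpha$, and compact sets $K_\alpha\subset S_+\setminus\Theta_\alpha$, such that $F_0=\sum_\alpha f_\alpha\otimes1_{K_\alpha}$ satisfies
$$\|F-F_0\|_1<\kappa,\qquad\sigma(K_\alpha)+\sigma(\Theta_\alpha)>\tfrac12-\kappa. \tag{6}$$

To do so, approximate $F/f$ (set to $0$ where $f=0$) in $L^1(B\times S_+)$ by a function $\sum_i1_{B_i}(y)\phi_i(\theta)$. Here $\{B_i\}$ is a finite Borel partition of $B$, and each $\phi_i$ takes values in $\{0,1/m,\dots,1\}$. For $\alpha=(i,l)$ with $1\le l\le m$, put
$$f_\alpha=f1_{B_i}/m,\qquad U_\alpha=\{\phi_i\ge l/m\}.$$
Then $\sum_\alpha f_\alpha\otimes1_{U_\alpha}$ approximates $F$. By Lemma 1, approximate $S_+\setminus U_\alpha$ by a finite union of slabs $\Theta_\alpha$. Finally, approximate $S_+\setminus\Theta_\alpha$ from inside by a compact set $K_\alpha$. This gives (6).

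Since $\|F\|_1\le1/8$, (6) implies
$$\sum_\alpha\|f_\alpha\|_1\,\sigma(\Theta_\alpha)\ge\tfrac38-2\kappa. \tag{7}$$

**Step 2: parameters.** Let $C_1=\max_\alpha C(K_\alpha,\Theta_\alpha)$ and $C_2=2\sum_\alpha\|f_\alpha\|_\infty$. Make the following choices, in this order.

- Choose $D$ with $2C_1|\Omega_k|/(Da_k)\le\kappa^2$ for all $k\le k_0$.
- By (3), choose $k_1>k_0$ with $C_2\sum_{k\ge k_1}\|A_k1_B\|_\infty\le\kappa$.
- Apply Lemma 2 to each $(K_\alpha,\Theta_\alpha)$ with $\tau=\kappa/(DHa_{k_1})$. Call the densities $g_\alpha$ and their marginals $p_{\alpha,\theta}$.
- Choose $k_2>k_1$ with $\sup_{\alpha,\theta}\|p_{\alpha,\theta}\|_\infty\le Da_{k_2}$.
- Take a sufficiently large integer $N$, and put $\delta=D/N$.

**Step 3: the construction.** Choose $(\alpha_i,y_i)$, $1\le i\le N$, independently, with
$$\mathbb P(\alpha_i=\alpha,\ y_i\in dy)=f_\alpha(y)\,dy.$$
Put
$$h_i(y)=g_{\alpha_i}^\delta(y_i^{-1}y),\qquad f'=\frac1N\sum_ih_i,\qquad F'=\frac1N\sum_ih_i\otimes1_{K_{\alpha_i}}.$$
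For large $N$, the function $f'$ is a probability density with compact support in $B$. In terms of group convolution,
$$\mathbb Eh_i=\sum_\alpha f_\alpha*g_\alpha^\delta,\qquad\mathbb EF'=\sum_\alpha(f_\alpha*g_\alpha^\delta)\otimes1_{K_\alpha}.$$
The $g_\alpha^\delta$ are approximate identities, and $\int g_\alpha^\delta(y^{-1})\,dy\to1$. So for large $N$,
$$\mathbb Eh_i\le C_21_B,\qquad\|\mathbb EF'-F_0\|_1\le\kappa. \tag{8}$$

Call $v=(y_i\operatorname{Exp}(\delta z),\theta)$, with $z\in\operatorname{supp}g_{\alpha_i}$, *$i$-good* if
$$\theta\in\Theta_{\alpha_i},\qquad p_{\alpha_i,\theta}(\theta\cdot z)\ge DHa_{k_1},\qquad\frac1N\sum_{j\ne i}\sum_{k=k_1}^{k_2}A_kh_j(\pi_kv)\le\frac12. \tag{9}$$
Define
$$V(y,\theta)=\frac1N\sum_ih_i(y)\,1_{\{(y,\theta)\text{ is }i\text{-good}\}}.$$
Since $K_\alpha$ and $\Theta_\alpha$ are disjoint subsets of $S_+$, the pair $(f',F'+V)$ is admissible.

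**Step 4: property (c).** If $V(v)>0$, then $v$ is $i$-good for some $i$. Put $\rho=p_{\alpha_i,\theta}(\theta\cdot z)/D$, which lies in $[Ha_{k_1},a_{k_2}]$. By (4) and $N\delta=D$,
$$|N^{-1}A_kh_i(\pi_kv)-\rho/a_k|\le\tfrac12\qquad(k_1\le k\le k_2)$$
when $N$ is large. By (9), the other $h_j$ contribute at most $1/2$ to $A_kf'(\pi_kv)$. Thus (c) holds for every outcome.

**Step 5: property (a).** Let $k\le k_0$. The function $T_kF'$ is the mean of $N$ independent, identically distributed nonnegative functions. Each has integral at most $1$ and, by (5), supremum at most $2C_1/(\delta a_k)$. Hence
$$\mathbb E\|T_kF'-\mathbb ET_kF'\|_2^2\le\frac{2C_1}{N\delta a_k}=\frac{2C_1}{Da_k}.$$
Cauchy–Schwarz on $\Omega_k$, together with (6) and (8), gives $\mathbb E\|T_kF'-T_kF\|_1\le3\kappa$. So (a) fails with probability at most $3k_0\kappa/\epsilon=3/100$.

**Step 6: property (b).** The number $\mathbb E\|V\|_1$ is the probability that $v=(y_1\operatorname{Exp}(\delta z),\theta)$ is $1$-good, where $z$ is drawn from $g_{\alpha_1}$ and $\theta$ independently from $\sigma$.

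By (7), the first condition in (9) has probability at least $3/8-2\kappa$. Given $\alpha_1$ and $\theta\in\Theta_{\alpha_1}$, the variable $\theta\cdot z$ has density $p_{\alpha_1,\theta}$, supported on a set of measure at most $\tau$. So the second condition fails with conditional probability at most $\tau DHa_{k_1}=\kappa$.

The point $v$ is independent of the $h_j$ with $j\ne1$. By (8) and the choice of $k_1$, the left side of the third condition has expectation at most $\kappa$. So that condition fails with probability at most $2\kappa$.

Thus $\mathbb E\|V\|_1\ge3/8-5\kappa\ge5/16$. Since always $\|V\|_1\le1/2$, property (b) has probability at least $1/4$. Some outcome therefore satisfies (a), (b) and (c). ∎

## 5. Thinning and the failure of weak type

Suppose, for a contradiction, that there is $C_0\ge1$ with
$$\big|\{\sup_kA_kf\ge\lambda\}\big|\le C_0\|f\|_1/\lambda\qquad(f\ge0,\ \lambda>0). \tag{10}$$
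Fix an integer $M\ge256C_0$, and put
$$q=\tfrac14Q^{-M},\qquad L=1+\log_2(4/q),\qquad s=\frac q{8C_0},\qquad H=s^{-L}.$$
These constants stay fixed throughout the iteration. Note that $qH\ge8$.

**Proposition 5.** *Assume (10), and let $f',V,k_1,k_2$ be given by Proposition 4 with this $H$. Then there is a Borel function $G$ with $0\le G\le V$ and*
$$\sum_{k=k_1}^{k_2}|\{T_kG>\tfrac12\}|-\frac M{16}\|G\|_1\ge\frac M{32H}. \tag{11}$$

*Proof.* All indices $k,l$ below lie in $[k_1,k_2]$.

**Step 1: each vector serves at least $M$ radii.** Put $W=[qH,H]$ and
$$\nu(v)=\#\{k:A_kf'(\pi_kv)\in W\}.$$
We claim that
$$M\le\nu(v)\le L\qquad\text{whenever }V(v)>0. \tag{12}$$
By (2), the numbers $\rho/a_k$ in (c) decrease from at least $H$ to at most $1$, with successive ratios in $[2,Q]$. At least $M$ of them lie in $[Q^{-M}H/2,H/2]=[2qH,H/2]$, and by (c) these indices are counted by $\nu(v)$. Conversely, every counted index has $\rho/a_k\in[qH/2,2H]$, and there are at most $L$ such indices. This proves (12).

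Put $u_k=T_kV$, so that $u_k\le A_kf'$, and let
$$Y_k=\{x:A_kf'(x)\in W,\ u_k(x)\ge sH\}.$$
By (1), (b) and (12),
$$\sum_k\int_{\{A_kf'\in W\}}u_k=\int V\nu\ge M/4.$$
The sets $\{A_kf'\in W\}\subset\Omega_k$ are disjoint, and by (10) their total measure is at most $C_0/(qH)$. Removing the points where $u_k<sH$ therefore costs at most $sC_0/q=1/8$. Hence
$$\sum_k\int_{Y_k}u_k\ge M/8. \tag{13}$$

**Step 2: random thinning.** Define $t_k=u_k/H$ on $Y_k$ and $t_k=1$ elsewhere. Then $s\le t_k\le1$.

Partition $X$ into countably many Borel cells of diameter less than $\zeta$. Attach an independent uniform variable on $[0,1]$ to each pair consisting of an index $k$ and a cell. Let $U_k(x)$ be the variable attached to $k$ and the cell containing $x$. Put
$$\xi_k(x)=\frac{1_{\{U_k(x)\le t_k(x)\}}}{t_k(x)},\qquad G(v)=\frac{V(v)}H\prod_k\xi_k(\pi_kv).$$
By (12), when $V(v)>0$ at most $L$ factors differ from $1$, and each is at most $1/s$. Thus $0\le G\le V$. The factors are independent with mean $1$, so
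$$\mathbb E\|G\|_1=\|V\|_1/H\le1/(2H). \tag{14}$$

**Step 3: the other radii average out.** By (1), $T_kG=H^{-1}\xi_kw_k$, where
$$w_k(x)=\int_SV(\Phi_{-r_k}(x,\omega))\prod_{l\ne k}\xi_l\big(x\operatorname{Exp}((r_l-r_k)\omega)\big)\,d\sigma(\omega).$$
The variable $w_k(x)$ is independent of $\xi_k(x)$ and has mean $u_k(x)$. Its integrand is bounded by $H\|V\|_\infty$.

For $l\ne k$,
$$d\big(x\operatorname{Exp}((r_l-r_k)\omega),\,x\operatorname{Exp}((r_l-r_k)\omega')\big)\ge2r_*|\omega-\omega'|.$$
So the integrands at $\omega$ and $\omega'$ are independent whenever $2r_*|\omega-\omega'|\ge\zeta$. Since $n\ge2$, it follows that $\operatorname{Var}w_k(x)\to0$ uniformly in $x$ as $\zeta\to0$.

Since $u_k\ge sH$ on $Y_k$, we can fix $\zeta$ so small that
$$\mathbb P\big(w_k(x)>u_k(x)/2\big)\ge\tfrac12\qquad\text{for all }k\text{ and all }x\in Y_k.$$
For $x\in Y_k$, the event $\xi_k(x)\neq0$ has probability $u_k(x)/H$. On that event, $T_kG(x)=w_k(x)/u_k(x)$. Hence $\mathbb P(T_kG(x)>1/2)\ge u_k(x)/(2H)$, and (13) gives
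$$\mathbb E\sum_k|\{T_kG>\tfrac12\}|\ge\frac M{16H}.$$
Together with (14), this shows that the left side of (11) has expectation at least $M/(32H)$. Some outcome satisfies (11). ∎

**The contradiction.** For an admissible pair $(f,F)$, define
$$\Gamma(F)=\sum_{k\ge1}|\{T_kF>\tfrac12\}|-\frac M{16}\|F\|_1.$$
We have $T_kF\le A_kf$, and the annuli $\Omega_k$ are disjoint. So by (10) the sum is at most $2C_0$. In particular $\Gamma(F)\le2C_0$.

Suppose that $\Gamma(F)\ge0$. Then $\|F\|_1\le32C_0/M\le1/8$, so Proposition 4 applies. Since $T_1$ preserves integrals, property (a) gives $\big|\|F'\|_1-\|F\|_1\big|\le\epsilon$. By lower semicontinuity, we can choose $k_0$ large and then $\epsilon$ small so that (a) implies
$$\sum_{k\le k_0}|\{T_kF'>\tfrac12\}|-\frac M{16}\|F'\|_1\ge\Gamma(F)-\frac M{64H}. \tag{15}$$

Apply Propositions 4 and 5. The pair $(f',F'+G)$ is admissible. Since $k_1>k_0$ and the $T_k$ are positive, adding (11) and (15) gives
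$$\Gamma(F'+G)\ge\Gamma(F)+\frac M{64H}.$$
Start with any admissible pair $(f,0)$ and repeat. Each step increases $\Gamma$ by at least the same positive amount, contradicting $\Gamma\le2C_0$.

Thus (10) is false, and $\mathcal M_E$ is not of weak type $(1,1)$ in case (1) of Theorem A.

## 6. Completion of the proof of Theorem A

**Small radii.** Let $R>0$. Apply case (1) in $\mathbb R^n$ with $r_k=2^k$. By truncating the set of radii and approximating in $L^1$, we obtain $k_0$ and $0\le f\in C_c(\mathbb R^n)$ with
$$\big|\{\max_{1\le k\le k_0}A_{2^k}f>1\}\big|>R\|f\|_1.$$
For $\delta=2^{-m}$, define $f_\delta$ on $X$ by $f_\delta(\operatorname{Exp}(\delta w))=f(w)$. As $m\to\infty$, the metric in these coordinates, divided by $\delta^2$, converges smoothly on bounded sets to the Euclidean metric. Hence
$$A_{2^k\delta}f_\delta(\operatorname{Exp}(\delta w))\to A_{2^k}f(w),\qquad\delta^{-n}\|f_\delta\|_1\to\|f\|_1.$$
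By Fatou's lemma, for large $m$,
$$\big|\{x\in B(o,1):\sup_{j\ge1}A_{2^{-j}}f_\delta(x)>1\}\big|>R\|f_\delta\|_1. \tag{16}$$
Since $R$ is arbitrary, weak type $(1,1)$ fails in case (2).

**Restricted weak type.** Suppose that $|\{\mathcal M_E1_P>\lambda\}|\le C|P|/\lambda$ for all Borel sets $P$ and all $\lambda>0$. Let $f$ be an integrable Borel function with $0\le f\le1$. Take independent uniform variables $U(y)$ on cells of diameter less than $\zeta$, as in Section 5, and put $P=\{y:U(y)<f(y)\}$.

Then $\mathbb E|P|=\|f\|_1$ and $\mathbb EA_r1_P(x)=A_rf(x)$. As in Step 3 of Proposition 5, $\operatorname{Var}A_r1_P(x)\to0$ as $\zeta\to0$. So $\mathcal M_Ef(x)>\lambda$ implies $\mathbb P(\mathcal M_E1_P(x)>\lambda)\to1$. Fatou's lemma gives
$$|\{\mathcal M_Ef>\lambda\}|\le C\|f\|_1/\lambda.$$
By homogeneity and monotone convergence, $\mathcal M_E$ would be of weak type $(1,1)$, which we have disproved.

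**Divergence.** We use Stein's random translation argument [18]. By (16), there are $f_m\ge0$ and sets $P_m\subset B(o,1)$ of positive measure with
$$\sup_jA_{2^{-j}}f_m>m\ \text{ on }P_m,\qquad\|f_m\|_1\le2^{-m}|P_m|.$$
Choose points $y_{m,i}$, $1\le i\le\lceil1/|P_m|\rceil$, independently and uniformly in $B(o,2)$. The function $f=\sum_{m,i}f_m(y_{m,i}^{-1}\,\cdot)$ is integrable.

For $x\in B(o,1)$, the set $\{y:x\in yP_m\}=xP_m^{-1}$ lies in $B(o,2)$ and has measure comparable to $|P_m|$. So the events $x\in\bigcup_iy_{m,i}P_m$, which are independent for different $m$, have probabilities bounded below. By Borel–Cantelli and Fubini, some outcome gives $\sup_jA_{2^{-j}}f=\infty$ almost everywhere on $B(o,1)$.

Each $A_{2^{-j}}f$ is finite almost everywhere, so the upper limit is also infinite almost everywhere on this ball. Finally, cover $X$ by countably many translates of $B(o,1)$, and sum the corresponding translates of $f$ with summable positive weights. ∎

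## 7. Proof of Theorem B

In this section $X=\mathbb H^n$, $\gamma=(n-1)/2$ and $\langle\lambda\rangle=1+|\lambda|$.

### Necessity

Fix $k,j$, and put $\delta=2^{-j-k_-}/10$ and $R=2^je^{k_+}$. Then $\sinh t\approx R\delta$ for $t\in I_k$. Choose a continuous $f$ with $1_{B(o,3\delta)}\le f\le1_{B(o,4\delta)}$.

If $t\in E\cap I_k$ and $|d(o,x)-t|\le\delta$, then the sphere of radius $t$ about $x$ has a cap of radius $\delta$ inside $B(o,3\delta)$. Hence $A_tf(x)\gtrsim R^{1-n}$. The set of such $x$ has measure $\gtrsim N_{k,j}\delta^nR^{n-1}$. Weak type $(p,p)$ therefore forces
$$N_{k,j}\lesssim R^{(n-1)(p-1)},$$
and so $p\ge p_E$.

### Sufficiency

The full maximal operator is bounded for $p>n/(n-1)$ [9, 11], and in particular for $p>2$. So assume $p_E<p\le2$, and fix $\beta$ with
$$\beta(E)<\beta<(n-1)(p-1).$$
Then $N_{k,j}\lesssim(2^je^{k_+})^\beta$, and $\eta:=((n-1)(p-1)-\beta)/p$ is positive.

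**Multiplier bounds.** The spectral multiplier of $A_t$ is the spherical function
$$\varphi_\lambda(t)=c_n(\sinh t)^{2-n}\int_{-t}^t(\cosh t-\cosh s)^{\gamma-1}e^{i\lambda s}\,ds;$$
see [20, §2]. We use the standard estimate
$$|\partial_t^l\varphi_\lambda(t)|\lesssim\langle\lambda\rangle^l(1+t)e^{-\gamma t}\big(1+\langle\lambda\rangle\min(t,1)\big)^{-\gamma},\qquad l=0,1. \tag{17}$$

To check it, put $h=\min(t-|s|,1)$. The $i$-th derivative of the amplitude in $s$ is $O((\sinh t)^{\gamma-1}h^{\gamma-1-i})$. Decompose smoothly and dyadically in $h$, and integrate by parts. Each piece contributes
$$O\big((1+t)(\sinh t)^{-\gamma}h^\gamma(1+h|\lambda|)^{-n}\big).$$
Summing over dyadic $h\lesssim\min(t,1)$ gives the case $l=0$. The case $l=1$ follows from the case $l=0$ in dimension $n+2$ and the identity
$$\partial_t\varphi_\lambda^{(n)}(t)=-n^{-1}(\lambda^2+\gamma^2)\sinh t\;\varphi_\lambda^{(n+2)}(t).$$

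**Decomposition.** Let $\chi\ge0$ be smooth, supported in $[-1,1]$, and equal to $1$ near $0$. For $m\ge0$, let $P_m$ have kernel $c_m\chi(2^md(x,y))$, normalized so that $P_m1=1$. Its multiplier $\mu_m$ satisfies
$$|\mu_m|\le1,\qquad|1-\mu_m|\lesssim2^{-m}\langle\lambda\rangle,\qquad|\mu_m|\lesssim(2^m/\langle\lambda\rangle)^{2n}.$$
The second bound follows from (17), since $\mu_m(\lambda)$ is an average of $\varphi_\lambda(t)$ over $t\le2^{-m}$. The third holds because the kernel of $\Delta^nP_m$ has $L^1$ norm $O(2^{2mn})$.

Put $R_m=I-(I-P_m^2)^n$. This is a polynomial in $P_m$ divisible by $P_m^2$, so
$$\|R_mf\|_1+2^{-m}\|\nabla R_mf\|_1\lesssim\|P_mf\|_1. \tag{18}$$
From now on write $m=j+k_-$. Define $D_{k,0}=R_{k_-}$, and $D_{k,j}=R_m-R_{m-1}$ for $j\ge1$. Then $\sum_jD_{k,j}f=f$ uniformly for $f\in C_c$. Put
$$\mathcal M_{k,j}f=\sup_{t\in E\cap I_k}|A_tD_{k,j}f|.$$

For $k\le0$ and $t\in I_k$, the kernel of $A_tD_{k,0}$ is $O(2^{-kn})$ and is supported where $d(x,y)\lesssim2^k$. So $\sup_{k\le0}\mathcal M_{k,0}$ is dominated by a local Hardy–Littlewood maximal operator, and is bounded on $L^p$.

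In all remaining cases, the multiplier $d_{k,j}$ of $D_{k,j}$ is $O(\omega_m^n)$, where
$$\omega_m(\lambda)=\min\big(2^{-m}\langle\lambda\rangle,\,2^m/\langle\lambda\rangle\big).$$
By (17), for $t\in I_k$,
$$\big(|\varphi_\lambda(t)|+2^{-m}|\partial_t\varphi_\lambda(t)|\big)\,|d_{k,j}(\lambda)|\lesssim(1+k_+)(2^je^{k_+})^{-\gamma}\omega_m(\lambda). \tag{19}$$

Cover $E\cap I_k$ by $N_{k,j}$ intervals $J\subset I_k$ of length $2^{-m}$. On each of them,
$$\sup_J|u|^r\lesssim2^m\int_J\big(|u|^r+|2^{-m}u'|^r\big)\,dt,\qquad r=1,2. \tag{20}$$
Since $|\partial_tA_th|\le A_t|\nabla h|$, (18) and (20) give
$$\|\mathcal M_{k,j}f\|_1\lesssim N_{k,j}\big(\|P_mf\|_1+\|P_{m-1}f\|_1\big)\lesssim N_{k,j}\|f\|_1, \tag{21}$$
with the convention $P_{-1}=0$.

**Large radii.** For $k\ge1$, (19), (20) and Plancherel's theorem give
$$\|\mathcal M_{k,j}\|_{2\to2}\lesssim k\,(2^je^k)^{\beta/2-\gamma}.$$
Interpolation with (21) yields $\|\mathcal M_{k,j}\|_{p\to p}\lesssim k(2^je^k)^{-\eta}$. This is summable over $k\ge1$ and $j\ge0$.

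**Small radii.** For $j\ge1$ put $\mathcal M^{(j)}=\sup_{k\le0}\mathcal M_{k,j}$. Since $\sum_m\omega_m^2\lesssim1$, (19) and (20) give
$$\|\mathcal M^{(j)}f\|_2^2\le\sum_{k\le0}\|\mathcal M_{k,j}f\|_2^2\lesssim2^{j(\beta-2\gamma)}\|f\|_2^2. \tag{22}$$

Let $h$ have mean zero and support in a ball $B(y,r)$ with $r\lesssim1$. The operator $\mathcal M_{k,j}$ enlarges supports by $O(2^k)$. So $\mathcal M_{k,j}h$ vanishes outside $B(y,2r)$ unless $2^k\gtrsim r$. Also $\|P_mh\|_1\lesssim\min(1,2^mr)\|h\|_1$. By (21),
$$\int_{X\setminus B(y,2r)}\mathcal M^{(j)}h\lesssim2^{j\beta}\sum_{2^k\gtrsim r}\min(1,2^{j-k}r)\,\|h\|_1\lesssim j2^{j\beta}\|h\|_1. \tag{23}$$

Since $\mathcal M^{(j)}$ enlarges supports by $O(1)$, we may localize to a boundedly overlapping family of balls of fixed radius. On these balls the measure is uniformly doubling. The Calderón–Zygmund decomposition [5], with (22) for the good part and (23) for the bad part, then gives
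$$\|\mathcal M^{(j)}\|_{L^1\to L^{1,\infty}}\lesssim j2^{j\beta}.$$
Interpolation with (22) gives $\|\mathcal M^{(j)}\|_{p\to p}\lesssim j2^{-j\eta}$. Summing over $j$ completes the proof. ∎
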